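\documentclass[12pt]{article}
\usepackage{amssymb,amsthm,amsmath}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\ep}{\varepsilon}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Top}{\operatorname{top}}
\newcommand{\Bot}{\operatorname{bot}}

\title{Orbit equivalence for \\ Cantor systems without minimality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine which \'etale equivalence relations with infinite classes on the Cantor set are orbit equivalent to AF relations. Minimality is not assumed. It follows that every free action of a locally virtually nilpotent group on the Cantor set is orbit equivalent to an AF relation. We also show that every free $\Z^d$-action on the Cantor set has the same orbits as a single homeomorphism, and that this fails for non-free actions. This answers a question of Kang and Jackson.
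\end{abstract}

\section{Introduction}

This paper concerns the orbit structure of dynamical systems on a compact, metrizable, totally disconnected space $X$, the main case being the Cantor set. The systems are \'etale equivalence relations, among them the orbit relations of free actions of countable groups.

\begin{df}
An equivalence relation $R$ on $X$ is \emph{\'etale} if it is given a second countable, locally compact Hausdorff groupoid topology for which the projections $R\to X$ are local homeomorphisms. It is \emph{AF} if moreover it is an increasing union of compact open subrelations.
\end{df}

\begin{df}
Relations $R$ on $X$ and $R'$ on $X'$ are \emph{orbit equivalent} if some homeomorphism $X\to X'$ carries the $R$-classes onto the $R'$-classes. A relation is \emph{affable} if it is orbit equivalent to an AF relation.
\end{df}

In measurable dynamics, every amenable equivalence relation is hyperfinite and is generated by one transformation \cite{OW,CFW}. In the Borel setting these two properties are equivalent \cite{DJK}, and they hold for actions of abelian \cite{GJ}, locally nilpotent \cite{SS} and polycyclic groups \cite{CJMST}. None of these theorems requires the system to be indecomposable.

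The topological theory was built for minimal systems. Minimal actions of $\Z$ \cite{GPS1}, of $\Z^2$ \cite{GMPS1} and of $\Z^d$ \cite{GMPS3} on the Cantor set are affable, and therefore have the same orbits as a homeomorphism. Kang and Jackson recently asked whether minimality can be removed from this last conclusion \cite[Question 2.12]{KJ}, and whether the conclusion holds for all actions of amenable groups \cite[Question 2.9]{KJ}.

We give necessary and sufficient conditions for an \'etale relation with infinite classes to be affable, and use them to answer both questions. Minimality can be removed for free $\Z^d$-actions, and $\Z^d$ can be replaced by any one-ended virtually nilpotent group. The conclusion fails for some non-free actions of $\Z^2$ and for some free actions of amenable groups. We do not decide whether all free \emph{minimal} actions of amenable groups are affable. Our criterion reduces that problem to condition (A1) of Section 2.

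As in \cite{GMPS3}, the plan is to find a large AF subrelation and then absorb the remainder. Without minimality there are three difficulties.

a) The absorption theorems of \cite{GPS2,GMPS2,M} are stated for minimal AF relations. In Sections 3 and 4 we prove one for arbitrary aperiodic AF relations. We keep the device of those papers, which is to shift an infinite sequence of copies of the part being absorbed. Minimality is replaced by the requirement that the copies preserve orbit closures.

b) It is no longer enough that the boundary of a tile be small compared with the tile. It has to be small inside each clopen set, however rarely that set is visited. Such tilings need not exist, even for amenable groups. In Section 5 we construct them under the conditions of our criterion.

c) A non-minimal AF relation need not be generated by a homeomorphism. In Section 7 we construct the homeomorphism for free actions of groups with one end.

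\section{Main results}

Let $R$ be an \'etale relation on $X$. For $K\subset R$ and $A\subset X$, let $K[A]$ be the set of $y$ such that $(x,y)\in K$ for some $x\in A$. We call $R$ \emph{aperiodic} if every class $R[x]$ is infinite. A \emph{partial map} of $R$ is a homeomorphism between clopen sets whose graph is a compact open subset of $R$. A measure on a closed set $C$ is \emph{invariant} if it is preserved by all Borel bijections between subsets of $C$ with graph in $R$. It suffices to check this for restrictions of partial maps.

\begin{df}
We consider the following conditions on $R$.
\begin{itemize}
\item[(A1)] $R$ is the union of an increasing sequence of subrelations which are closed in $X\times X$ and have finite classes.
\item[(A2)] Every non-empty set $U\cap Z$, where $U$ is clopen and $Z$ is closed and $R$-invariant, carries an invariant probability measure.
\end{itemize}
\end{df}

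Both conditions are invariant under orbit equivalence, and both pass to the restriction of $R$ to a clopen set. These are our two main theorems.

\begin{thm}\label{main}
An aperiodic \'etale equivalence relation on $X$ is affable if and only if it satisfies {\rm(A1)} and {\rm(A2)}.
\end{thm}

\begin{thm}\label{single}
Let $R$ be the orbit relation of a free action of a finitely generated one-ended group on $X$. Then $R$ is affable if and only if it is the orbit relation of a homeomorphism of $X$.
\end{thm}

They are proved in Sections 6 and 7. In Proposition \ref{nil} we check (A1) and (A2) for free actions of groups whose finitely generated subgroups have polynomial growth. This gives the following.

\begin{cor}\label{Zd}
Every free action of a countable, locally virtually nilpotent group $G$ on the Cantor set is affable. If $G=\Z^d$, or more generally if $G$ is finitely generated and is either $\Z$ or not virtually cyclic, then the action has the same orbits as a single homeomorphism.
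\end{cor}

The Appendix shows that the second assertion fails for a non-free action of $\Z^2$ and for a free action of the infinite dihedral group. It also shows that every group containing a free subsemigroup on two generators has a free action violating (A2). A finitely generated elementary amenable group either is virtually nilpotent or contains such a subsemigroup \cite{C}. Hence:

\begin{cor}
Let $G$ be a finitely generated elementary amenable group. All free actions of $G$ on the Cantor set are affable if and only if $G$ is virtually nilpotent.
\end{cor}

For a minimal relation, (A2) just asks for an invariant probability measure on $X$. So the classification of minimal AF relations in \cite{GPS1} extends to all minimal \'etale relations which have such a measure and satisfy (A1).

\bigskip

We now fix some conventions. A \emph{graph} in $R$ is a symmetric compact open subset $K$; its powers $K^m$ are taken under composition. A \emph{tiling} is a compact open subrelation containing the diagonal, and its classes are \emph{tiles}. A graph has bounded degree, and it generates a tiling exactly when its components have bounded size. We put
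\[
\partial_Kt=\{x\in t\mid K[x]\not\subset t\}.
\]
Every graph (loops ignored) can be properly coloured by finitely many clopen sets. Hence maximal separated sets, and maximal disjoint families of paths or cycles of bounded length, can be chosen clopen by the greedy method. All such choices, and all choices made inside tiles, are understood to be locally constant.

A \emph{tower system} for a tiling $F$ is a finite clopen partition of $X$ into \emph{floors}, grouped into \emph{towers}, such that each tile consists of one point from every floor of some tower. This tower is the \emph{type} of the tile. A tower system for $F'\supset F$ \emph{refines} the given one if its floors lie in the old floors, and the floors of two points in an $F'$-tile determine whether they are $F$-related. Refinements with arbitrarily small floors always exist.

\section{Thin sets and partial transversals}

In this section $S$ is an AF relation on $X$. By \cite[Theorem 3.9]{GPS2} we may take $X$ to be the path space of a Bratteli diagram and $S$ to be tail equivalence. We telescope the diagram freely. Let $S_n$ be the tiling which relates paths that agree after the $n$-th edge. The type of an $S_n$-tile is its vertex at level $n$. The edges ending at a vertex $w$ of level $n+1$ correspond to the $S_n$-tiles inside a tile of type $w$.

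\begin{df}
A closed set $Y$ is a \emph{partial transversal} for $S$ if it meets each class at most once. A closed set $Y$ is \emph{$S$-thin} if for every clopen $U$ and $\ep>0$ there is $n$ such that
\begin{equation}\label{thin}
\#(t\cap Y\cap U)\leq\ep\,\#(t\cap U)\quad\text{for all $S_n$-tiles }t.
\end{equation}
\end{df}

The inequality passes to unions of tiles, so thinness does not depend on the diagram. Note that \eqref{thin} is required for every $U$, including sets which are null for all invariant probability measures.

\begin{lem}\label{basic}
\begin{enumerate}
\item If \eqref{thin} holds for a closed set $Y$, it holds for some clopen neighbourhood of $Y$.
\item Finite unions of thin sets, and images of thin sets under partial maps of $S$, are thin. A partial transversal is thin if none of its points is isolated in its class.
\item Let $Y$ be thin, $n\geq0$ and $\ep>0$. For all large $m$ and all vertices $v,w$ of levels $n,m$, the points of $Y$ traverse at most a proportion $\ep$ of the paths from $v$ to $w$.
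\item If $S$ is aperiodic and $Y_1,Y_2,\dots$ are thin, there is a thin set $Y$ with $\bigcup_jY_j\subset S[Y]$.
\end{enumerate}
\end{lem}
\begin{proof}
(1). Let clopen sets $V_j$ decrease to $Y$. The points whose tile violates \eqref{thin} for $V_j$ form decreasing clopen sets with empty intersection, so one of them is empty.

(2). The first statement follows from the definition, since a partial map has its graph in some $S_n$. For the second, $\#(S_n[x]\cap U)\to\infty$ for $x\in Y\cap U$, uniformly by compactness.

(3). Let $U$ be the set of points passing through $v$, and let $h$ be the size of a tile of type $v$. By (1), some clopen $V\supset Y$ satisfies \eqref{thin} with $\ep/h$ at all large levels $m$. We may assume that $V$ is a union of cylinders of length $m$. In a tile $t$ of type $w$, each traversed path from $v$ to $w$ then contributes a point to $t\cap V\cap U$, while $\#(t\cap U)$ is $h$ times the number of all such paths.

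(4). Telescope so that every $S_{n+1}$-tile contains at least $n$ $S_n$-tiles of some one type, and select one of them, in a position depending only on the type of the larger tile. Put $Z_0=X$, and let $Z_{n+1}$ consist of the points of $Z_n$ in the selected tiles. Then $Z_n$ meets each $S_n$-tile once. So every neighbourhood of $Z=\bigcap Z_n$ meets every class. The set $Z$ is thin: if $U$ is a union of cylinders of length $n$ and an $S_{n+1}$-tile $t$ meets $Z\cap U$, then $\#(t\cap U)\geq n$.

Using finitely many partial maps, replace $Y_j$ by a thin set $Y_j'$ with the same saturation and within distance $1/j$ of $Z$. Then $Y=Z\cup\bigcup_jY_j'$ is closed. It is thin by (1) and (2), because every neighbourhood of $Z$ contains all but finitely many $Y_j'$.
\end{proof}

The next lemma is a non-minimal counterpart of the splitting theorem of \cite{M}.

\begin{lem}\label{split}
If $A$ is $S$-thin, there is an open AF subrelation $S'\subset S$ with the following properties.
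\begin{enumerate}
\item Every $S$-class disjoint from $A$ is an $S'$-class.
\item Every $S'$-class in $S[A]$ contains exactly one point of $A$, and this point is not isolated in the class.
\item Every $S'$-class is dense in the $S$-class containing it.
\end{enumerate}
\end{lem}
\begin{proof}
Consider the paths $p$ of length $n+1$ which begin some point of $A$. After telescoping, Lemma \ref{basic} (3) lets us assign to them distinct edges $e(p)$, such that $e(p)$ is parallel to the last edge of $p$ and is not traversed by $A$.

We put a spanning tree on every tile, with a linear order on its edges, depending only on the type. In an $S_{n+1}$-tile, first list the edges of the trees of its $S_n$-tiles. Next, for each $p$ as above, join the point in position $p$ to a point of the $S_n$-tile in position $e(p)$. Finally add edges to complete a spanning tree.

Each edge joins two components of the forest formed by the earlier edges. Delete it if both of these components meet $A$. This is a closed condition, so the remaining edges generate an open subrelation $S'$. It is AF, because each compact open subset of $S'$ generates a tiling contained in some $S_n$.

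By induction along the list, a component of the forest which misses $A$ stays connected after the deletions, and one which meets $A$ falls into pieces containing one point of $A$ each. This gives (1) and the first part of (2).

Let $a\in A$ begin with the path $p$ of length $n+1$. The edge from $a$ to the $S_n$-tile in position $e(p)$ is not deleted, since at that stage this tile is a whole component and misses $A$. So for every $n$, the class $S'[a]$ contains an $S_n$-tile which is different from $S_n[a]$ and has the same type. The remaining assertions follow.
\end{proof}

The following extension lemma is proved by Krieger's back-and-forth method \cite{K}. For minimal relations, see \cite{GPS2,MR}.

\begin{lem}\label{extend}
Let $\theta:A\to B$ be a homeomorphism between partial transversals for $S$, such that $S[a]$ and $S[\theta(a)]$ have the same closure for each $a\in A$. Then $\theta$ extends to a homeomorphism $h$ of $X$ with $(h\times h)(S)=S$.
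\end{lem}
\begin{proof}
Suppose that we have a tower system for a tiling $F\subset S$ and a partial map $g$ of $S$ from $X$ onto $X$, such that
\begin{equation}\label{trace}
\theta(A\cap P)=B\cap g(P)\quad\text{for every floor }P.
\end{equation}
Initially $F$ is the diagonal, $X$ is the only floor and $g$ is the identity. Put $F'=(g\times g)(F)$. Given a refinement of the tower system, we claim that there is an involutive partial map $\sigma:X\to X$, preserving $F'$ and each $g(P)$, such that $\sigma g$ satisfies \eqref{trace} for the refinement.

For $b\in B$, let $W(b)$ be the image under $g$ of the new floor containing $\theta^{-1}(b)$. It lies in the same set $g(P)$ as $b$. It contains $g(\theta^{-1}(b))$, which is in the closure of $S[b]$. Hence $S[b]$ meets $W(b)$. The set $B_0=\{b\in B\mid b\notin W(b)\}$ is clopen in $B$. So on a clopen neighbourhood $N$ of $B_0$ there is a map $\gamma$, given piecewise by partial maps, which preserves each $g(P)$ and has $\gamma(b)\in W(b)$ for $b\in B_0$.

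For $b\in B_0$, the points $b$ and $\gamma(b)$ are distinct and lie in the same $g(P)$, so they are not $F'$-related. As $B$ is a partial transversal, the tiles $F'[b]$ and $F'[\gamma(b)]$, for $b\in B_0$, are all distinct and miss $B\setminus B_0$. By compactness, and because the diagonal is open in $F'$, this remains true for $b\in N$ after shrinking $N$. Let $\sigma$ interchange $F'[b]$ and $F'[\gamma(b)]$ for $b\in N$, respecting the sets $g(P)$, and fix all other points. Then $\sigma(b)\in W(b)$ for all $b\in B$, which proves the claim.

Apply the claim alternately to $(g,\theta)$ and to $(g^{-1},\theta^{-1})$. We obtain tilings $F_k$ with tower systems, and maps $g_k$, such that on both sides the tilings exhaust $S$ and the diameters of the floors tend to zero. For $k\geq j$, the images under $g_k$ of $F_j$ and of its floors do not depend on $k$. Hence $g_k$ converges uniformly to a homeomorphism $h$ with $(h\times h)(F_j)=(g_j\times g_j)(F_j)$ for all $j$. By \eqref{trace}, $h$ extends $\theta$.
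\end{proof}

\section{An absorption theorem}

We first restate (A1) in the form used in \cite{GJ,SS,KJ}.

\begin{lem}\label{En}
An \'etale relation $R$ satisfies {\rm(A1)} if and only if there are tilings $E_n$ such that every element of $R$ lies in $E_n$ for all large $n$.
\end{lem}
\begin{proof}
Given $E_n$, the relations $\bigcap_{m\geq n}E_m$ verify (A1). Conversely, let $C_n$ verify (A1), and let graphs $K_n$ increase to $R$. Fix $n$, and choose graphs $\Gamma_j$ decreasing to the compact set $C_n\cap K_n$. Suppose that for each $j$ some point $x_j$ has a $\Gamma_j$-component with more than $j$ points. We may assume $x_j\to x$. For each $m$, connected subgraphs of $\Gamma_j$ with $m$ vertices through $x_j$ accumulate at a connected subgraph of $C_n\cap K_n$ through $x$. It still has $m$ vertices, since the diagonal is open in $R$. Thus $C_n[x]$ is infinite, a contradiction. So some $\Gamma_j$ generates a tiling, which we take as $E_n$.
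\end{proof}

Whenever $R$ satisfies (A1) we fix such tilings, with $E_0$ the diagonal. Let $r_n(x)$ be a point chosen in the tile $E_n[x]$. The following coding goes back to Gao and Jackson \cite{GJ}.

\begin{lem}\label{code}
There are continuous maps $\ell_n$ from $X$ to finite sets, $n\geq0$, which together separate points, such that $(x,y)\in R$ if and only if $\ell_n(x)=\ell_n(y)$ for all large $n$.
\end{lem}
\begin{proof}
Cover the compact set $\{(r_{n+1}(x),r_n(x))\mid x\in X\}\subset R$ by the disjoint graphs of finitely many partial maps. Let $\gamma_n^x$ be the one sending $r_{n+1}(x)$ to $r_n(x)$. Choose a clopen partition $\mathcal{Q}_n$ so fine that, for $k<n$, each of the finitely many compositions $\gamma_k^x\circ\dots\circ\gamma_{n-1}^x$ maps its members to sets of diameter less than $1/n$. Let $\ell_n(x)$ record $\gamma_n^x$ and the member of $\mathcal{Q}_n$ containing $r_n(x)$.

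If $(x,y)\in R$, then $r_n(x)=r_n(y)$ for all large $n$, and so the labels eventually agree. If $\ell_n(x)=\ell_n(y)$ for all $n\geq k$, then $r_k(x)=r_k(y)$. Hence $(x,y)\in R$, and $x=y$ when $k=0$.
\end{proof}

Let $\overline\N=\{1,2,\dots,\infty\}$ be the one-point compactification of $\N$.

\begin{lem}\label{copies}
Let $R$ satisfy {\rm(A1)}, and let $S$ be an open AF subrelation whose classes are dense in the corresponding $R$-classes. Let $Y$ be a partial transversal for $S$, none of whose points is isolated in its $S$-class. Then there is a continuous injection $\Theta:Y\times\overline\N\to X$ such that:
\begin{enumerate}
\item its range is $S$-thin and disjoint from $S[Y]$;
\item $\Theta(y,k)$ and $\Theta(y',k')$ are $S$-related if and only if $k=k'$ and $(y,y')\in R$;
\item $S[\Theta(y,k)]$ and $S[y]$ have the same closure.
\end{enumerate}
\end{lem}
\begin{proof}
Let $\Lambda_n$ be the finite set of values of $(\ell_n(y),\min\{k,n\})$. We telescope a Bratteli diagram for $S$ inductively, level $0$ being the root. Once level $n$ is chosen, let $u_n(y)$ and $v_n(y)$ be the vertices of $y$ and $r_n(y)$ at that level.

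For $y\in Y$, the class $S[r_{n+1}(y)]$ is dense in the closure of $R[y]$, which is a perfect set. Therefore it contains infinitely many paths through each of $u_n(y)$ and $v_n(y)$. By compactness and Lemma \ref{basic} (2), (3), we can choose level $n+1$ so that:
\begin{itemize}
\item for every $y\in Y$, there is an edge from $u_n(y)$ to $v_{n+1}(y)$, and there are at least $2(n+1)\#\Lambda_n$ edges from $v_n(y)$ to $v_{n+1}(y)$;
\item $Y$ traverses at most half of the edges between any two vertices.
\end{itemize}
For each pair $(v,w)$ of the form $(v_n(y),v_{n+1}(y))$, fix an injection $e_{v,w}$ of $\Lambda_n$ into the edges from $v$ to $w$ which $Y$ does not traverse. Let $\Theta(y,k)$ be the path whose $(n+1)$-st edge is
\[
e_{v_n(y),v_{n+1}(y)}\bigl(\ell_n(y),\min\{k,n\}\bigr).
\]
This map is continuous. It is injective and satisfies (2) by Lemma \ref{code}. Its range uses no edge traversed by $Y$, and between levels $n$ and $n+1$ it uses at most a proportion $1/(2n+2)$ of any family of parallel edges. This gives (1).

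The class of a point meets a cylinder ending at a vertex $v$ exactly when $v$ leads to a vertex of that point. Every vertex of $\Theta(y,k)$ is a vertex of a point of $R[y]$, and every vertex of $y$ leads to a vertex of $\Theta(y,k)$. This gives (3).
\end{proof}

\begin{thm}\label{absorb}
Let $R$ be an aperiodic \'etale relation satisfying {\rm(A1)}, and let $S$ be an open AF subrelation. Suppose that
\begin{enumerate}
\item $S[x]$ is dense in $R[x]$ for every $x$;
\item there are countably many $S$-thin sets such that $R[x]=S[x]$ whenever $S[x]$ misses all of them.
\end{enumerate}
Then $R$ and $S$ are orbit equivalent.
\end{thm}
\begin{proof}
By (1), $S$ is aperiodic. So by Lemma \ref{basic} (4) we may assume that there is a single thin set $Y$ in (2). Let $S'\subset S$ be given by Lemma \ref{split} for $Y$. It suffices to show that $R$ is orbit equivalent to $S'$, because the same argument applies with $S$ in place of $R$.

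Apply Lemma \ref{copies} to $S'$ and $Y$, and let $B$ be the range of $\Theta$. Let $S''\subset S'$ be given by Lemma \ref{split} for $B$. Then $A=Y\cup B$ is a partial transversal for $S''$, and the $S''$-classes are dense in the $R$-classes. The relation $R$ is generated by $S''$ and $R|A$, while $S'$ is generated by $S''$ and $S'|B$.

Define a homeomorphism $\theta:A\to B$ by
\[
\theta(y)=\Theta(y,1),\qquad\theta(\Theta(y,k))=\Theta(y,k+1),
\]
where $\infty+1=\infty$. Since $B$ misses $S'[Y]=R[Y]$, we have $R|A=(R|Y)\sqcup(S'|B)$. By Lemma \ref{copies}, $\theta$ carries $R|A$ onto $S'|B$ and preserves the closures of $S''$-classes. Lemma \ref{extend} extends it to a homeomorphism preserving $S''$. This homeomorphism carries $R$ onto $S'$.
\end{proof}

\section{Tilings with relatively small boundaries}

In this section $R$ is an \'etale relation satisfying (A1); finite classes are allowed. For clopen sets $A,B$, write $kA\preceq lB$ if there is an injection $A\times\{1,\dots,k\}\to B\times\{1,\dots,l\}$ given piecewise by finitely many partial maps.

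We need a form of comparison. For minimal systems, comparison was recently proved by Glasner and Liu \cite{GL} and by Elek and Tim\'ar \cite{ET}. The idea of iterating a three-to-two implication, as in the next lemma, is taken from \cite{ET}.

\begin{lem}\label{32}
If $3^hA\preceq2^hB$ for some $h\geq1$, then $A\preceq B$.
\end{lem}
\begin{proof}
It is enough to treat $h=1$, and then to apply this case repeatedly to the product of $R$ with the full relation on a finite set.

Fix an injection witnessing $3A\preceq2B$. Regard each point of $B$ which is hit as an edge joining the one or two points of $A$ sent to it. We obtain a multigraph on $A$, possibly with loops. We have to give each vertex an incident edge, injectively and in a locally constant way.

Let $f_n(e)$ be $0$ if the ends of $e$ are $E_n$-related and $1$ otherwise. These continuous functions tend to zero pointwise, hence weakly. By Mazur's theorem, some finite convex combination satisfies $\sum\lambda_nf_n<1/3$ everywhere. Let $b$ bound the size of the tiles of the $E_n$ involved.

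Choose a maximal family of disjoint cycles of length at most $b$, counting loops and double edges as cycles. Call a vertex \emph{near} if it is within distance $b$ of these cycles, and \emph{far} otherwise. Orient the cycles and give their vertices the outgoing edges. Give every other near vertex an edge leading closer to the cycles. These edges are distinct and have only near ends.

For each $n$ involved, remove the edges with $f_n=1$ and choose a root in every remaining component. The components have at most $b$ vertices, so those containing a far vertex are trees. For a far vertex $x$ and an edge $e$ at $x$, let $p(x,e)$ be the sum of the $\lambda_n$ for which the path from $x$ to its root begins with $e$. There are three edges at $x$, so we may give $x$ an edge with $p(x,e)\leq1/3$. If $e$ joins far vertices $x$ and $y$, then
\[
p(x,e)+p(y,e)=1-\sum\lambda_nf_n(e)>2/3.
\]
Hence $e$ is not given to both.
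\end{proof}

\begin{lem}\label{compare}
Let $B,V,V'$ be clopen, where $V$ and $V'$ are disjoint and each meets every class. If $2\mu(B)<\mu(V)$ for all invariant probability measures $\mu$ on $X$, then $B\preceq V\cup V'$.
\end{lem}
\begin{proof}
We use \cite[Proposition 2.1]{OPR}: in an ordered abelian semigroup, if $x$ is dominated by a multiple of $y$ and $f(x)<f(y)$ for all states $f$ normalized at $y$, then $(m+1)x\leq my$ for some $m$. Apply it to the semigroup of formal sums of clopen sets, ordered by $\preceq$. A state normalized at $V$ is finite on $X$, so it is a multiple of an invariant probability measure. Therefore $2mB\preceq mV$ for some $m$.

This gives a bipartite multigraph between $B$ and $V$ in which every clopen $B'\subset B$, with neighbour set $N(B')$, satisfies $2mB'\preceq mN(B')$. For any $L$ there is a clopen matching with no augmenting path of length at most $2L+1$. Indeed, switching along a maximal disjoint family of shortest augmenting paths increases their minimal length \cite{HK}; compare \cite{EL}.

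Let $B_0\subset B$ be the unmatched set, and let $B_{j+1}$ be $B_j$ together with the partners of the points of $N(B_j)$. For $j<L$ all of $N(B_j)$ is matched, so $2mB_j\preceq mB_{j+1}$. Choose $k$ with $B\preceq kV'$. Then $2^LmB_0\preceq mkV'$, where $m$ and $k$ do not depend on $L$. Take $h$ with $2^h\geq mk$, and then $L$ with $2^L\geq3^h$. By Lemma \ref{32}, $B_0\preceq V'$. The rest of $B$ is matched into $V$.
\end{proof}

The first step of the next proof is the exhaustion argument of \cite{CFW}.

\begin{lem}\label{folner}
Suppose that $R$ also satisfies {\rm(A2)}. For every graph $\Gamma$ and $0<\ep<1/5$, there is a tiling whose tiles satisfy $\#\partial_\Gamma t\leq5\ep\,\#t$.
\end{lem}
\begin{proof}
The $\Gamma$-components with fewer than $1/\ep$ points cover a clopen set and can serve as tiles. Restricting to the complement, we may assume that there are none. Let $\Delta$ bound the degree of $\Gamma$, and choose $\delta>0$ with $\delta+2\delta/\ep<\ep/4$. Below, $\mu$ ranges over the invariant probability measures on $X$.

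Put $X_0=X$. The $E_n$-tiles divide $X_{n-1}$ into cells. Obtain $X_n$ by removing every cell $c$ from which at most $\delta\#c$ edges lead to $X_{n-1}\setminus c$. Counting the edges leaving the other cells, we get
\[
\delta\,\mu(X_n)\leq\Delta\,\mu(\{x\mid\Gamma[x]\not\subset E_n[x]\})\to0.
\]
By Dini's theorem, we may stop at an $n$ with $\mu(X_n)\leq\delta$ for all $\mu$.

An edge with exactly one end in a given removed cell was counted when the first of its ends was removed. So the union of the sets $\partial_\Gamma c$, over the removed cells, has measure at most $2\delta$. Call a removed cell \emph{good} if $\#\partial_\Gamma c\leq\ep\#c$, and let $B$ be the complement of the union of the good cells. Then $\mu(B)\leq\delta+2\delta/\ep<\ep/4$.

A good cell has at least $1/\ep$ points, whether or not its boundary is empty. Choose in it two disjoint sets of $\lceil\ep\#c\rceil$ points. Their unions over all good cells are disjoint clopen sets $V,V'$, and
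\[
\mu(V)\geq\ep(1-\ep/4)>2\mu(B).
\]
In particular the closed invariant set $X\setminus R[V]$ carries no invariant probability measure, and so it is empty by (A2). Thus $V$ and $V'$ meet every class. By Lemma \ref{compare}, $B\preceq V\cup V'$. Add each point of $B$ to the good cell containing its image. A cell $c$ receives at most $4\ep\#c$ points, and the lemma follows.
\end{proof}

\begin{prop}\label{relative}
Suppose that $R$ satisfies {\rm(A1)} and {\rm(A2)}. Given a tiling $F$, a graph $K$, finitely many clopen sets $U$ and $\ep>0$, there is a tiling $F'\supset F$ such that
\[
\#(\partial_Kt\cap U)\leq\ep\,\#(t\cap U)
\]
for each of the sets $U$ and every $F'$-tile $t$.
\end{prop}
\begin{proof}
The inequality passes to unions of tiles, so we can treat one set $U$ at a time. We may assume $F\subset K$. Let $\Gamma=K^5\cap(U\times U)$ and $0<\eta<1$. By Lemma \ref{folner} for $R|U$, there is a tiling of $U$ whose tiles $c$ satisfy $\#\partial_\Gamma c\leq\eta\#c$.

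For each $F$-tile $s$ meeting $K[U]$, choose $u(s)\in K[s]\cap U$. For each $c$, unite the $F$-tiles with $u(s)\in c$ into one tile $t$. Leave the other $F$-tiles, which miss $U$, unchanged. This defines $F'$.

If $x\in U$ and $K^3[x]\cap U\subset c$, then $K[x]\subset t$. It follows that $t\supset c\setminus\partial_\Gamma c$. It also follows that for $x\in\partial_Kt\cap U$, the point $u(F[x])\in K^2[x]$ lies in $\partial_\Gamma c$. So if $\Delta$ bounds the degree of $K^2$, then
\[
\#(\partial_Kt\cap U)\leq\Delta\eta\,\#c,\qquad\#(t\cap U)\geq(1-\eta)\#c.
\]
It remains to take $\eta$ small.
\end{proof}

\section{Affability}

\begin{lem}\label{large}
Let $F$ be the union of increasing tilings $F_n\subset R$, and let $K$ be a graph. Suppose that for every clopen $U$ and $\ep>0$, the tiles of some $F_n$ satisfy $\#(\partial_Kt\cap U)\leq\ep\#(t\cap U)$. Then $\{x\mid K[x]\not\subset F[x]\}$ is $F$-thin, and $K[x]$ lies in the closure of $F[x]$ for every $x$.
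\end{lem}
\begin{proof}
The set is closed because $F$ is open, and it meets each $F_n$-tile $t$ inside $\partial_Kt$. So it is thin. Let $\gamma$ be a partial map with graph in $K$, and let $U$ be a clopen neighbourhood of $x$ in its domain. For large $n$, the tile $t=F_n[x]$ has a point in $U\setminus\partial_Kt$, so $t$ meets $\gamma(U)$. Hence $\gamma(x)$ is in the closure of $F[x]$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
An AF relation $S=\bigcup S_n$ satisfies (A1). If $x\in U\cap Z$ as in (A2), every weak$*$ limit of the normalized counting measures on $S_n[x]\cap U$ is an invariant probability measure on $U\cap Z$. So both conditions are necessary.

Conversely, suppose that they hold, and let graphs $K_n$ increase to $R$. Enumerate the clopen sets. By Proposition \ref{relative} there are increasing tilings $F_n$ whose tiles satisfy $\#(\partial_{K_n}t\cap U)\leq\#(t\cap U)/n$ for the first $n$ clopen sets $U$. Their union $S$ is an open AF subrelation. By Lemma \ref{large}, its classes are dense in the $R$-classes, and the sets $Y_j=\{x\mid K_j[x]\not\subset S[x]\}$ are $S$-thin. An $S$-class missing all $Y_j$ is an $R$-class. Theorem \ref{absorb} shows that $R$ is orbit equivalent to $S$.
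\end{proof}

We turn to the verification of the two conditions. Recall from \cite{GWY} that an \'etale relation has \emph{dynamic asymptotic dimension less than $q$} if, for every graph $K$ in it, $X$ is covered by $q$ clopen sets in each of which the $K$-components have bounded size. The next proposition is due in substance to \cite{GJ,CJMST}; see also \cite[Theorem 2.35]{KJ}. We include a proof in our setting.

\begin{prop}\label{dad}
If $R$ is an increasing union of open subrelations $R_k$ of finite dynamic asymptotic dimension, then $R$ satisfies {\rm(A1)}.
\end{prop}
\begin{proof}
Let $R_k$ have dimension less than $q_k$, and put $J_k=2q_{k+1}$. We choose increasing graphs $K_k\subset R_k$, containing the diagonal and with union $R$, as follows. Given $K_k$, with path metric $d_k$, take a clopen cover $U_{k,1},\dots,U_{k,q_k}$ whose $K_k^{4J_k+2}$-components have bounded size. Call the components of $U_{k,i}$ the \emph{$k$-cells of colour $i$}. Take $K_{k+1}$ so large that $K_k[c]\subset K_{k+1}[x]$ whenever $c$ is a $k$-cell and $d_k(x,c)\leq2J_k+1$.

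Say that $W$ \emph{cuts} a set if that set meets both $W$ and its complement. Order the pairs $\alpha=(n,i)$, $i\leq q_n$, lexicographically, and put $W_\alpha^n=U_{n,i}$. By induction on $\alpha$, and downward induction on $k<n$, we define clopen sets $W_\alpha^k$ with the following property.
\begin{itemize}
\item[$(*)$] Each $K_k[x]$ is cut by at most $q_k$ of the sets $W_\alpha^k$ with $n>k$.
\end{itemize}
Call a $k$-cell $c$ \emph{active} for $\alpha$ if $W_\alpha^{k+1}$ cuts $K_k[c]$. In that case, let $j$ be the number of indices up to and including $\alpha$ for which $c$ is active. There are $q_{k+1}$ indices with $n=k+1$, so $j\leq J_k$ by $(*)$ at level $k+1$. Let $W_\alpha^k$ be the union of $W_\alpha^{k+1}$ and of the sets $K_k^{2j}[c]$, over the active cells.

Suppose that $W_\alpha^k$ cuts $K_k[x]$. Then $x$ lies in no active cell, so $W_\alpha^{k+1}$ does not cut $K_k[x]$. Hence one of the added sets does, which means that $d_k(x,c)\in\{2j,2j+1\}$. For each colour at most one pair $(c,j)$ has this property, and the pair determines $\alpha$. This proves $(*)$.

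If $W_\alpha^{k+1}$ does not cut $K_{k+1}[x]$, then $W_\alpha^k$ agrees with it on $K_k[x]$. By iteration, $W_\alpha^1$ agrees with it at $x$. This has two consequences. First, by $(*)$, a pair $(x,y)\in R$ is separated by only finitely many $W_\alpha^1$. Second, $U_{n,i}\subset W_{n,i}^1\subset K_n[U_{n,i}]$, so for each $n$ the sets $W_{n,i}^1$ cover $X$ and have $K_n$-components of bounded size. Therefore the pairs in $K_n$ separated by none of the $W_{n,i}^1$ generate a tiling $E_n$, and Lemma \ref{En} applies.
\end{proof}

\begin{prop}\label{nil}
If all finitely generated subgroups of a countable group $G$ have polynomial growth, then every free action of $G$ on $X$ satisfies {\rm(A1)} and {\rm(A2)}.
\end{prop}
\begin{proof}
Let $\Sigma\subset G$ be a finite symmetric set containing the identity. There is $q$ such that $\#\Sigma^{6r}\leq q\,\#\Sigma^r$ for arbitrarily large $r$. For such $r$, take a maximal clopen set $N$ whose points are at mutual $\Sigma$-distance greater than $2r$. A ball of radius $5r$ contains at most $q$ points of $N$. So $N$ splits into $q$ clopen sets $N_i$ in which distances exceed $5r$. The sets $\Sigma^{2r}N_i$ cover $X$ and have bounded $\Sigma^r$-components. Thus the subgroup generated by $\Sigma$ acts with dimension less than $q$, and (A1) follows from Proposition \ref{dad}.

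Let $x\in U\cap Z$ as in (A2), and put $a_r=\#(\Sigma^rx\cap U)$. Along a subsequence, $a_{r+1}/a_r\to1$. A limit of the corresponding normalized counting measures is a probability measure on $U\cap Z$ which is preserved by $g:U\cap g^{-1}U\to gU\cap U$ for all $g\in\Sigma$. Let $\Sigma$ increase to $G$ and take a further limit.
\end{proof}

\section{Groups with one end}

Let $G$ be a one-ended group with a finite symmetric generating set, acting freely on $X$. Assume that the orbit relation $R$ satisfies (A1) and (A2). Each orbit is a copy of the Cayley graph. Distances, adjacency, connectedness and the boundary $\partial t$ refer to this graph.

The hypothesis on ends enters only through the following lemma.

\begin{lem}\label{holes}
For every $M$ there is $\rho(M)$ with the following property. Every set $Z$ of at most $M$ vertices lies in a set $Z'$, contained in the $\rho(M)$-neighbourhood $N$ of $Z$, such that for any $t\supset N$, two points of $t\setminus Z'$ which are connected in $t$ are connected in $t\setminus Z'$.
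\end{lem}
\begin{proof}
Let $H(z,r)$ be the ball of radius $r$ about $z$, together with the finite components of its complement. It is finite, and its complement is connected. Choose $r^+$ so that the $r^+$-ball about $z$ contains $H(z,r)$, and contains a path outside $H(z,r)$ between any two of its outer neighbours. Put $r_0=0$ and $r_{j+1}=r_j+2r_j^+$.

Start with $j=0$ and with $Z$ as the set of centres. If two centres are within distance $2r_j^+$, discard one and increase $j$ by one. This stops with $j\leq M$, and the $r_j$-balls about the remaining centres cover $Z$. Let $Z'$ be the union of the sets $H(z,r_j)$ over these centres. The $r_j^+$-balls about them are disjoint, so a path can be diverted around each $H(z,r_j)$ inside its own ball. Take $\rho(M)=\max_{j\leq M}r_j^+$.
\end{proof}

We shall construct increasing tilings $F_n$, with tower systems which refine one another and whose floors shrink in diameter to zero. Every type $w$ of level $n+1$ will have a \emph{core} $C(w)$, which is a non-empty set of types of level $n$. Two types of the same level are \emph{linked} if their cores meet. At level $0$, $F_0$ is the diagonal, there is one type, and its core consists of a formal symbol $*$. Let $q_n$ be the number of types of level $n$, and put $L_n=2(n+2)q_n$.

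\begin{prop}\label{cores}
The tilings and cores can be chosen so that, for every tile $t$ of level $n+1$ and type $w$, the following hold.
\begin{enumerate}
\item Every tile of level $n+1$ adjacent to $t$ has a type linked to $w$.
\item Both $C(w)$ and the set of all types of level $n$ occurring in $t$ are connected under linking.
\item For each $v\in C(w)$, at least $L_n$ tiles of type $v$ lie in $t\setminus\partial t$.
\item $\#(\partial t\cap U)\leq\#(t\cap U)/(2L_n)$ for each floor $U$ of level $n$.
\end{enumerate}
\end{prop}
\begin{proof}
Suppose that level $n$ is constructed. Write $q=q_n$, and let $h$ and $D$ bound the size and the diameter of its tiles. Define $N_0=0$ and, for $0\leq i\leq q$,
\[
\rho_i=\rho(qhN_i),\qquad N_{i+1}=N_i+2(L_n+\beta_i),
\]
where $\beta_i$ is $qhN_i$ times the size of a ball of radius $\rho_i$. Let $\rho=\max_i\rho_i+D+1$. Choose $\eta>0$ less than $1/(N_{q+1}+2)$, $1/(2h)$ and $1/(4L_n)$. Apply Proposition \ref{relative} to $F_n$ and $\eta$, with $K$ the set of pairs at distance at most $\rho$, and with the floors of level $n$ and their translates by generators as the clopen sets.

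Let $t$ be one of the resulting tiles. We are going to divide it into tiles of level $n+1$. Let $m_v$ be the number of tiles of type $v$ in $t$. Choose $i\leq q$ such that no $m_v$ lies in $(N_i,N_{i+1}]$, and call $v$ \emph{frequent} if $m_v>N_{i+1}$. By the type of a point we mean the type of its $F_n$-tile.

If a point of $\partial_Kt$ has type $v$, then $m_v\geq1/\eta$, so $v$ is frequent. The type of a point $sx\notin t$, with $x\in t$ and $s$ a generator, is frequent as well. Indeed, if $U$ is the floor of $sx$, then $t\cap s^{-1}U$ has at least $1/\eta$ points, and $s$ maps at least $1/\eta-1$ of them into $t\cap U$.

Let $Z$ be the set of points of $t$ whose type is not frequent. It has at most $qhN_i$ points, and its $\rho$-neighbourhood lies in $t$. Take $Z'$ from Lemma \ref{holes}. Then $\#Z'\leq\beta_i$, and the $(D+1)$-neighbourhood of $Z'$ lies in $t$.

Divide the frequent types into their components under linking. For $x\in t\setminus Z'$, let $\kappa(x)$ be the component of the type of $x$. Adjacent points have linked types, by (1) at the previous level (trivially if $n=0$). Every connected component of $t$ meets $\partial t$, which is disjoint from $Z'$. So by Lemma \ref{holes}, $\kappa$ extends uniquely to a function on $t$ which is constant on connected components. It is also constant on $F_n$-tiles, because a tile meeting $Z'$ lies in a ball contained in $t$. The level sets $t'$ of $\kappa$ are the new tiles, and the value of $\kappa$ on $t'$ is its core. Note that $\partial t'=t'\cap\partial t$.

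If $x\in t'$ is adjacent to $y\notin t'$, then $y\notin t$. The types of $x$ and $y$ are frequent and linked, so both belong to the core of $t'$. By symmetry this gives (1). Every point of $t'$ is joined to $\partial t'$ by a path in $t'$, which gives (2), the core types being present in $t'$ by (3).

For (3), let $v$ be in the core of $t'$. At most $h\eta m_v\leq m_v/2$ tiles of type $v$ meet $\partial t$, and at most $\beta_i$ meet $Z'$. The others lie in $t'\setminus\partial t'$, and there are at least $m_v/2-\beta_i\geq L_n$ of them. For (4), if $\partial t'$ meets a floor $U$ of $v$, then $v$ is in the core. Hence $\#(t'\cap U)\geq m_v-\beta_i\geq m_v/2$, while $\#(\partial t'\cap U)\leq\eta m_v$.

Finally, choose a refining tower system with small floors, so fine that the type of a new tile determines its core and the positions of its boundary points.
\end{proof}

The homeomorphism below is a Vershik map in the sense of \cite{HPS}. Euler circuits were used to order Bratteli diagrams in \cite{BY}.

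\begin{proof}[Proof of Theorem \ref{single}]
If $R$ is the orbit relation of a homeomorphism, it comes from a free $\Z$-action. So it is affable by Theorem \ref{main} and Proposition \ref{nil}. Conversely, let $R$ be affable. It satisfies (A1) and (A2), so Proposition \ref{cores} applies.

\medskip
\noindent\emph{Segments.}
We give each tile a cyclic order, depending only on its type $v$. We also cut this order at certain \emph{gaps}, one for each $u\in C(v)$, which carries the label $u$. The arcs between the gaps are the \emph{segments}. One gap is distinguished, and $\Top(v)$ and $\Bot(v)$ denote the floors of the points just before and just after it. We require that a gap labelled $u$ be preceded by a point of $\Top(u)$ and followed by a point of $\Bot(u)$. At level $0$ a tile is one point with one gap, and $\Top(*)=\Bot(*)=X$.

Suppose that this is done at level $n$. A \emph{circuit} is a cyclic arrangement of all the segments of some tiles of level $n$, in which each segment ends with the label with which the next begins. Two circuits made of different tiles can be spliced into one at any two places carrying the same label.

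Let $t$ be a tile of level $n+1$ and type $w$, and put $q=\#C(w)$. For $v\in C(w)$, splice two tiles of type $v$ at their distinguished gaps. The result has two places where a point of $\Top(v)$ is followed by a point of $\Bot(v)$. Mark one of them with $v$. Every label in $C(v)$ still occurs at an unmarked place. So by (2) we can splice these $q$ circuits, at unmarked places, into one circuit $c$.

Open $c$ at an unmarked place and join $q(n+2)$ copies of it in a cycle. By (3), the copies can be made of distinct tiles in $t\setminus\partial t$. For the $i$-th element $v$ of $C(w)$, put the gap labelled $v$ at the place marked $v$ in copy number $i(n+2)$. Each of the $q$ resulting segments contains $n+1$ whole copies of $c$. By (2), all the remaining tiles of level $n$ in $t$ can be spliced, one at a time, into the first segment. This completes the induction.

The segments of level $n$ form a tiling $S_n\subset F_n$, and $S_n\subset S_{n+1}$. Put $S=\bigcup S_n$ and $F=\bigcup F_n$.

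\medskip
\noindent\emph{The homeomorphism.}
Let $X_{\max}$ and $X_{\min}$ be the closed sets of points which are last, respectively first, in their segments at every level. The successor map is a homeomorphism $T:X\setminus X_{\max}\to X\setminus X_{\min}$.

Let $x\in X_{\max}$, and let $v_n$ be the label of the gap of level $n+1$ following $x$. Then $x\in\Top(v_n)$. So $v_n$ is the type of $x$ at level $n$, and the distinguished gap of $v_n$ has label $v_{n-1}$. Hence the floors $\Bot(v_n)$ decrease to a point of $X_{\min}$, which we call $T(x)$. By symmetry, $T$ maps $X_{\max}$ bijectively onto $X_{\min}$. Since labels match at every level, $T(\Top(v_n))\subset\Bot(v_{n-1})$. Thus $T$ is continuous at $x$, and it is a homeomorphism of $X$.

The $S$-classes are infinite and lie in $T$-orbits. So $T$ generates a free action, and $S$ is an open AF subrelation both of $R$ and of the orbit relation $R_T$. We check the hypotheses of Theorem \ref{absorb} for both inclusions.

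\medskip
\noindent\emph{Thin sets.}
Let $Y$ be the closed set of points having a neighbour outside their $F$-class. Let $U$ be a floor of level $n$ and $t$ a tile of level $n+1$. The set $Y\cap t\subset\partial t$ lies in the first segment $s$ of $t$, and $s$ contains all but at most $L_n$ points of $t\cap U$. If $\partial t$ meets $U$, then $\#(t\cap U)\geq2L_n$ by (4). Applying (4) again, we get $\#(s\cap Y\cap U)\leq\#(s\cap U)/L_n$. So $Y$ is $S$-thin.

Let $W_n$ be the union, over all tiles of level $n+1$, of the copies of $c$ which received a gap. It is a clopen union of $F_n$-tiles. A segment of level $n+1$ has at most four points in $W_n\cap U$, and if it has any, it has at least $2(n+1)$ points in $U$. Hence the sets $Y_k=\bigcap_{n\geq k}W_n$ are $S$-thin.

If $x$ lies in no $Y_k$, then $F_n[x]\subset S_{n+1}[x]$ for infinitely many $n$, so $S[x]=F[x]$. If moreover $S[x]$ misses $Y$, then $S[x]=R[x]$. Also $X_{\max}\cup X_{\min}\subset Y_0$, so an $S$-class missing $Y_0$ is a $T$-orbit.

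\medskip
\noindent\emph{Density.}
By (4) and Lemma \ref{large}, the closure of an $F$-class is invariant under the generators. So $F$-classes are dense in $R$-classes.

Let $x\in Y_k$ and $y\in F[x]$. For large $n$, the points $x$ and $y$ lie in one tile of level $n+1$, and the type of $F_n[x]$ is in its core. The segment $S_{n+1}[y]$ contains a whole tile of that type. Hence $S[y]$ is dense in $F[x]$. Since the other $F$-classes are $S$-classes, every $S$-class is dense in its $R$-class.

Finally, for $x\in X_{\max}$, the points $x$ and $T(x)$ have the same type at every level. So their $F$-classes, and therefore their $S$-classes, have the same closure. Thus every $S$-class is dense in its $T$-orbit.

\medskip
The relation $R_T$ satisfies (A1) by Proposition \ref{nil}. By Theorem \ref{absorb}, both $R$ and $R_T$ are orbit equivalent to $S$. Therefore a conjugate of $T$ has the $R$-classes as its orbits.
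\end{proof}

\appendix
\def\thesection{Appendix}
\section{Remarks on the hypotheses}
\def\thesection{\Alph{section}}

We give the three examples announced in Section 2. The first two have isolated points. Taking the product with a Cantor set, on which the group acts trivially, turns them into actions on the Cantor set with the same properties.

\begin{lem}\label{flux}
Let $R$ be an equivalence relation on $X$. Suppose that $X$ is the disjoint union of closed invariant sets $M,M'$ and of two classes $P,Q$, such that
\begin{enumerate}
\item the set of accumulation points of $P$ lies in $M\cup M'$ and meets both;
\item the set of accumulation points of $Q$ lies in $M\cup M'\cup P$ and contains $P$.
\end{enumerate}
Then $R$ is not the orbit relation of a homeomorphism.
\end{lem}
\begin{proof}
Suppose that $R=R_T$. Choose a clopen set $V\supset M$ disjoint from $M'$. The clopen set $V\triangle T^{-1}V$ misses $M\cup M'$, so the orbit $P$ crosses between $V$ and its complement finitely often. Both $P\cap V$ and $P\setminus V$ are infinite. After altering $V$ near finitely many points of $P$, and inverting $T$ if necessary, we may assume that $P$ leaves $V$ once and never enters it. By (2), $Q$ then has infinitely many points in $V\setminus T^{-1}V$ and finitely many in $T^{-1}V\setminus V$. This is impossible, since exits and entries alternate along an orbit.
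\end{proof}

\begin{ex}
Define $z\in\{0,1,2\}^{\Z^2}$ by $z(0,0)=2$, $z(m,n)=1$ for $n>0$, and $z(m,n)=0$ otherwise. The orbit closure of $z$ consists of the constant configurations $0$ and $1$, the orbit $P$ of the indicator function of the upper half-plane, and the orbit $Q$ of $z$. By Lemma \ref{flux}, this non-free $\Z^2$-action does not have the orbits of a homeomorphism.
\end{ex}

\begin{ex}
Write $\bar w$ for the reversal of a word $w$. Put $w_0=01$ and $w_{n+1}=w_n23\bar w_n$, and let $w$ be the one-sided limit word. Let $w_n'$ and $w'$ be copies of these words in a disjoint alphabet. The infinite dihedral group acts on two-sided sequences by shifts and reflections. Let $Q$ be the orbit of
\[
\cdots w_2w_2'\,w_1w_1'\,w_1w_1'\,w_2w_2'\cdots,
\]
and let $X$ be its closure. Then $X\setminus Q$ consists of the orbit $P$ of $\bar ww'$ and the subshifts $M,M'$ generated by $w$ and $w'$. These subshifts are invariant under reflection. They are minimal, since $w_n$ occurs in $w$ with bounded gaps.

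No point of $X$ contains a word $aa$ or $aba$, so no reflection has a fixed point. If $M$ or $M'$ contained a periodic point, it would be a single shift orbit, and then some reflection would fix that point. The points of $P$ and $Q$ are not periodic either. So the action is free. It is affable by Theorem \ref{main} and Proposition \ref{nil}, but by Lemma \ref{flux} it does not have the orbits of a homeomorphism. Thus Theorem \ref{single} fails for a group with two ends.
\end{ex}

The last example is the paradoxical construction familiar from the theory of supramenable groups; see \cite{KMR}.

\begin{ex}
Suppose that $a,b$ generate a free subsemigroup $P$ of a countable group $G$. Let $G$ act on $\{0,1\}^G$ by $(gz)(h)=z(hg)$. Let $Z$ be the orbit closure of the indicator function of $P$, and put $U=\{z\in Z\mid z(e)=1\}$. The sets $aU$ and $bU$ are disjoint and contained in $U$, because this holds on the dense orbit. The same is true in the product of $Z$ with a free action of $G$ on the Cantor set, which exists by \cite{HM}. This free action violates (A2). Hence it is not affable, and by Corollary \ref{Zd} for $\Z$ it does not have the orbits of a homeomorphism. This applies, for instance, to the lamplighter group and to every polycyclic group of exponential growth.
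\end{ex}

\end{document}
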